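\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}{Theorem}

\newcommand{\dd}{\textup{d}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}

\begin{document}

\title{\bf On the Lie algebroids of singular foliations in low dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}
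\maketitle

\begin{abstract}
We prove that every analytic singular foliation of a real or complex surface is
locally the image of the anchor of a Lie algebroid of finite rank, and that the
Lie algebroid exists globally if the surface is compact. The same construction
applies, in any dimension, to the germs of foliations having finite codimension
in the module of vector fields. The result on surfaces is sharp: in dimension
three, no Lie algebroid, even a smooth or a formal one, induces the foliation
generated by
$$(z-y)\left(x\partial_x+(x+y)\partial_y\right)$$
and by the vector fields vanishing to order three along the axis $x=y=0$.
\end{abstract}

{\small\textbf{\textit{MSC 2020 --}} 53D17 ; 32S65, 17B66}

\section*{Introduction}

Since the work of I. Androulidakis and G. Skandalis \cite{AS}, a \emph{singular
foliation} is usually understood as a locally finitely generated submodule $\F$
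of the sheaf $\Theta$ of vector fields, closed under the Lie bracket. The main
examples come from \emph{Lie algebroids}. A Lie algebroid is a locally free
module $\mathcal{A}$ of finite rank, endowed with a Lie bracket and with a
morphism of modules $\rho:\mathcal{A}\to\Theta$, the \emph{anchor}, such that
\[[a,fb]=f[a,b]+\rho(a)(f)\,b,\qquad \rho([a,b])=[\rho(a),\rho(b)].\]
We say that $\mathcal{A}$ \emph{induces} the foliation $\rho(\mathcal{A})$.

A locally free foliation is its own Lie algebroid \cite{Debord}. By a result of
K. Saito \cite{Saito}, this covers the vector fields tangent to a complex plane
curve. In \cite[Lemma 1.3]{AZ}, I. Androulidakis and M. Zambon exhibited a
foliation of $\mathbb{R}^2$ that no Lie algebroid induces, because its number of
local generators is unbounded. They asked what happens locally, or on a compact
manifold; see also \cite[Questions 3.1.3 and 3.1.4]{LLR}. In \cite{LLS},
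C. Laurent-Gengoux, S. Lavau and T. Strobl showed that an analytic foliation is
locally induced by a Lie $\infty$-algebroid. They also found an obstruction to
the existence of a Lie algebroid whose rank is the minimal number of generators
of $\F$. More recently, A. Davis, C.-Y. Hung, S. Ko and K. Qi \cite{DHKQ}
constructed a Lie algebroid inducing the foliation $\m^k\Theta$ of the vector
fields vanishing to order $k$ at a point. The purpose of this article is to find
the dimensions in which the local question has a positive answer for all
analytic foliations.

Throughout, $\K$ is $\mathbb{R}$ or $\C$, and \emph{analytic} means real
analytic or holomorphic accordingly. The first section is devoted to existence.
Its main result requires no hypothesis on the rank or on the singularities of
the foliation.

\begin{theorem}\label{T1}
Let $\F$ be an analytic singular foliation of a $\K$-analytic manifold $M$ of
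dimension two. In a neighborhood of any point, $\F$ is induced by an analytic
Lie algebroid. If $M$ is compact, then $\F$ is induced by an analytic Lie
algebroid defined on the whole of $M$.
\end{theorem}

The same construction extends the result of \cite{DHKQ} in every dimension.

\begin{theorem}\label{T2}
Let $\F$ be a germ of analytic singular foliation in $(\K^n,0)$ such that
$\dim_\K\Theta/\F<\infty$. Then $\F$ is induced by a germ of analytic Lie
algebroid.
\end{theorem}

In the second section, we show that a Lie algebroid which is transitive outside
an axis of $\K^3$ can force its foliation to have an additional symmetry. This
leads to the following example.

\begin{theorem}\label{T3}
Let $\F_0$ be the singular foliation of $\K^3$ given by
\[\F_0=\OO\cdot(z-y)\left(x\partial_x+(x+y)\partial_y\right)+(x,y)^3\,\Theta.\]
No Lie algebroid induces $\F_0$ in a neighborhood of the origin. This holds in
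the holomorphic, real analytic, $C^\infty$ and formal categories.
\end{theorem}

As a consequence, \emph{all the germs of analytic singular foliations in
$(\K^n,0)$ are induced by Lie algebroids if and only if $n\leq 2$}. Our methods
say nothing about the $C^\infty$ foliations of surfaces that have no analytic
generators.

\section{Lie algebroids inducing a foliation of a surface.}

We obtain Theorems \ref{T1} and \ref{T2} by describing $\F$ through the
infinitesimal symmetries of one section of a vector bundle. In this section, $M$
is a $\K$-analytic manifold, $\OO$ is its structure sheaf, and all the objects
are analytic. A coherent sheaf has \emph{finite length} if its support is finite
and its stalks have finite dimension over $\K$. Unless otherwise indicated,
tensor products are taken over $\K$.

\subsection{Free hull of a foliation.}

The dimension two enters through the fact that also underlies Saito's result
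\cite{Saito}. A regular local ring of dimension two has global dimension two,
and therefore
\begin{equation}\label{free}
\begin{array}{c}
\textit{on a surface, the kernel of a morphism between}\\
\textit{locally free sheaves of finite rank is locally free.}
\end{array}
\end{equation}

\begin{lemma}\label{hull}
Let $\F$ be a singular foliation of a surface. Its double dual $\G=\F^{**}$ is a
locally free singular foliation containing $\F$. The sheaf $\G/\F$ has discrete
support and stalks of finite dimension.
\end{lemma}

\begin{proof}
Dualizing a local presentation of $\F^*$ and using (\ref{free}), we see that
$\G$ is locally free. A stalk $\F_p$ is torsion free, hence free at every prime
ideal of $\OO_p$ other than the maximal ideal $\m$. Thus $\F_p$ embeds in $\G_p$
and the quotient is killed by some power $\m^j$. Since $\G/\F$ is coherent, this
gives the last assertion. The kernel of $\G\to\Theta^{**}=\Theta$ is a torsion
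subsheaf of $\G$, so it vanishes. Finally, let $\xi,\eta\in\G_p$ and
$f,g\in\m^j$. Then
\[fg[\xi,\eta]=[f\xi,g\eta]-\xi(g)\,f\eta+\eta(f)\,g\xi\ \in\F_p.\]
So the class of $[\xi,\eta]$ in $\Theta_p/\G_p$ is killed by $\m^{2j}$. This
module has projective dimension at most one, hence no nonzero element killed by
a power of $\m$. Therefore $[\xi,\eta]\in\G_p$.
\end{proof}

\begin{example}
Let $f\in\C\{x,y\}$ be reduced and let $\F$ be generated by
$f_y\partial_x-f_x\partial_y$, $f\partial_x$ and $f\partial_y$. Outside the
origin, $\F$ is the sheaf of all the vector fields tangent to $\{f=0\}$. Hence
$\G$ is the module of logarithmic vector fields of this curve.
\end{example}

The next lemma says that $\F$ is cut out in $\G$ by a condition on finitely many
jets. It holds in any dimension.

\begin{lemma}\label{jets}
Let $\F\subset\G$ be singular foliations such that $\G/\F$ has finite length.
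There is a coherent ideal $\J\subset\OO$ such that $\OO/\J$ has finite length,
the vector fields of $\F$ preserve $\J$, and
\[\G\cap(\F+\J\Theta)=\F.\]
\end{lemma}

\begin{proof}
Let $\J_0$ be the annihilator of $\G/\F$. For $\xi\in\F$, $f\in\J_0$ and
$\eta\in\G$, we have $\xi(f)\eta=[\xi,f\eta]-f[\xi,\eta]\in\F$. So $\F$
preserves $\J_0$ and its powers. The Artin--Rees lemma, applied at each point of
the support of $\G/\F$, gives
$\G\cap\J_0^k\Theta\subset\J_0\G\subset\F$ for $k$ large. We take $\J=\J_0^k$.
\end{proof}

\subsection{Construction of Lie algebroids with prescribed image.}

Let $\F\subset\G$ and $\J$ be as in Lemma \ref{jets}, and suppose that $\G$ is
locally free. Consider the algebra of finite dimension
\[B=\prod_{p\in M}B_p,\qquad B_p=\OO_p/\J_p.\]
The stalk $\F_p$ acts on $B_p$ by derivations. We denote by $\mathfrak{h}_p$ its
image in $\operatorname{Der}_\K(B_p)$, and we set
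$\mathfrak{h}=\prod_p\mathfrak{h}_p$. This is a Lie algebra of derivations of
$B$.

Following the point of view of A. Weil \cite{Weil}, we regard the subspace
defined by $\J$ as a single point of $M$ with coordinates in $B$.

\begin{definition}
The diagonal ideal $\I\subset\OO\otimes B$ is the kernel of the multiplication
$\mu:\OO\otimes B\to\OO/\J$. An equation of the diagonal is a pair
$(\mathcal{E},u)$, where $\mathcal{E}$ is a locally free $\OO$-module of finite
rank $N$ and $u$ is a global section of $\mathcal{E}\otimes B$ whose components
$u_1,\ldots,u_N$, in any local frame of $\mathcal{E}$, generate the ideal $\I$.
\end{definition}

\begin{example}\label{coordinates}
Suppose that $M$ is a neighborhood of $0$ in $\K^n$ and that $\OO/\J$ is
supported at $0$. Let $b_i\in B$ be the class of the coordinate $x_i$. Then
$\mathcal{E}=\OO^n$ and
\[u_i=x_i\otimes1-1\otimes b_i\]
form an equation of the diagonal. Indeed, the $b_i$ are nilpotent. So, at any
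point other than $0$, one of the $u_i$ is a unit. At $0$, the quotient of
$\OO_0\otimes B$ by the $u_i$ is killed by a power of $\m$, hence it equals
$B[x_1,\ldots,x_n]/(x_i-b_i)=B$.
\end{example}

Given a vector field $\xi$ and a section
$\delta=\sum f_\alpha\otimes\delta_\alpha$ of $\OO\otimes\mathfrak{h}$, we write
$\xi+\delta$ for the derivation of $\OO\otimes B$ defined by
\[(\xi+\delta)(g\otimes b)=\xi(g)\otimes b+\sum f_\alpha g\otimes\delta_\alpha(b).\]
These derivations are closed under the commutator, since
\[[\xi+\delta,\xi'+\delta']=[\xi,\xi']+
\bigl(\xi(\delta')-\xi'(\delta)+[\delta,\delta']\bigr),\]
where the vector fields act on the first factor of $\OO\otimes\mathfrak{h}$ and
the last bracket is $\OO$-bilinear.

\begin{lemma}\label{diagonal}
Let $q\in M$ and $\xi\in\Theta_q$. There exists
$\delta\in\OO_q\otimes\mathfrak{h}$ such that $\xi+\delta$ preserves $\I_q$ if
and only if $\xi\in\F_q+\J_q\Theta_q$.
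\end{lemma}

\begin{proof}
For $f\in\OO_q$, let $\bar f$ be its class in the factor $B_q$ of $B$. The ideal
$\I_q$ is generated by the elements $f\otimes1-1\otimes\bar f$; the choice $f=1$
accounts for the other factors of $B$. Write
$\delta=\sum f_\alpha\otimes\delta_\alpha$ and choose $\eta_\alpha\in\F_q$
inducing the component of $\delta_\alpha$ in $\mathfrak{h}_q$. Then
\[\mu\bigl((\xi+\delta)(f\otimes1-1\otimes\bar f)\bigr)=
\Bigl(\xi-\sum f_\alpha\eta_\alpha\Bigr)(f)\mod\J_q.\]
Hence $\xi+\delta$ preserves $\I_q$ exactly when
$\xi-\sum f_\alpha\eta_\alpha\in\J_q\Theta_q$. Any element of $\F_q$ occurs as
$\sum f_\alpha\eta_\alpha$ for some $\delta$, and the lemma follows.
\end{proof}

Let $(\mathcal{E},u)$ be an equation of the diagonal. We denote by $\mathcal{L}$
the sheaf of the triples $(\xi,\delta,\nabla)$, where $\xi\in\G$,
$\delta\in\OO\otimes\mathfrak{h}$ and $\nabla$ is a $\K$-linear endomorphism of
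$\mathcal{E}\otimes B$ such that
\[\nabla(\varphi s)=(\xi+\delta)(\varphi)\,s+\varphi\nabla s,\qquad
\varphi\in\OO\otimes B,\quad s\in\mathcal{E}\otimes B.\]
In a local frame of $\mathcal{E}$ we have $\nabla=\xi+\delta+g$, where $g$ is an
arbitrary $N\times N$ matrix with entries in $\OO\otimes B$. Thus $\mathcal{L}$
is a locally free $\OO$-module of finite rank. For $f\in\OO$ we have
$(\xi+\delta)(f\otimes1)=\xi(f)\otimes1$. So the commutator makes $\mathcal{L}$
a Lie algebroid with anchor $\rho(\xi,\delta,\nabla)=\xi$.

\begin{proposition}\label{construction}
Let $\mathcal{A}$ be the kernel of the $\OO$-linear map
\[\operatorname{ev}:\mathcal{L}\to\mathcal{E}\otimes B,\qquad
(\xi,\delta,\nabla)\mapsto\nabla u.\]
Then $\mathcal{A}$ is closed under the bracket and $\rho(\mathcal{A})=\F$. In
particular, if $\mathcal{A}$ is locally free, it is a Lie algebroid inducing
$\F$.
\end{proposition}

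\begin{proof}
The commutator of two operators that kill $u$ kills $u$. In a local frame,
\begin{equation}\label{ev}
\nabla u=(\xi+\delta)(u)+gu.
\end{equation}
When $g$ varies, $gu$ runs through all the vectors with entries in $\I$.
Therefore a germ $(\xi,\delta)$ comes from $\mathcal{A}$ if and only if
$(\xi+\delta)(u_i)\in\I$ for all $i$, that is, if and only if $\xi+\delta$
preserves $\I$. By Lemmas \ref{diagonal} and \ref{jets},
$\rho(\mathcal{A})=\G\cap(\F+\J\Theta)=\F$.
\end{proof}

\subsection{Foliations of finite codimension and foliations of surfaces.}

\begin{proof}[Proof of Theorem \ref{T2}]
On a small neighborhood of $0$, the sheaf $\Theta/\F$ is supported at $0$. We
apply Proposition \ref{construction} with $\G=\Theta$ and with the equation of
Example \ref{coordinates}. By (\ref{ev}), the image of $\operatorname{ev}$
contains all the vectors with entries in $\I$. It also contains the vectors
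$\xi(u)=(\xi(x_i)\otimes1)_i$, which map onto $(\OO/\J)^n$ under $\mu$. So
$\operatorname{ev}$ is a surjective morphism of locally free sheaves, and its
kernel is locally free.
\end{proof}

\begin{example}
The Lie algebroid just obtained has rank
\[n+\dim\mathfrak{h}+n(n-1)\dim B.\]
For $\F=\m^k\Theta$ we can take $\J=\m^k$, and then $\mathfrak{h}=0$. If $k=1$,
we recover the linear action of $\mathfrak{gl}_n$, of rank $n^2$. If $n=k=2$,
the foliation has six generators and the Lie algebroid has rank eight.
\end{example}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\G$ be given by Lemma \ref{hull}. If $M$ is compact, or if we replace $M$
by a small neighborhood of a point, then $\G/\F$ has finite length. By
(\ref{free}), the sheaf $\mathcal{A}$ of Proposition \ref{construction} is
locally free for any equation of the diagonal. It remains to find such an
equation.

In the local case, Example \ref{coordinates} provides one. In the compact case,
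it is enough to find a surjective morphism of $\OO$-modules
$\mathcal{E}^*\to\I$ with $\mathcal{E}$ locally free of finite rank. Indeed, its
composition with the inclusion $\I\subset\OO\otimes B$ is a section $u$ of
$\mathcal{E}\otimes B$ with the required property. Now $\I$ is a coherent
$\OO$-module. If $\K=\C$, we use the theorem of H.-W. Schuster \cite{Schuster}:
on a compact complex surface, any coherent sheaf is a quotient of a locally free
sheaf of finite rank. If $\K=\mathbb{R}$, we use Cartan's Theorem A
\cite{Cartan,Grauert}: on a real analytic manifold, any coherent sheaf is
generated by its global sections. By compactness, finitely many of them suffice.
\end{proof}

\begin{remark}
The global statement needs some finiteness assumption. As in \cite{AZ}, the
vector fields on $\K^2$ that vanish to order $k$ at $(k,0)$, for all $k\geq1$,
form an analytic foliation whose number of local generators is unbounded.
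\end{remark}

\section{An obstruction in dimension three.}

Let us set
\[E=x\partial_x+y\partial_y,\qquad X=E+x\partial_y.\]
The vector field $E$ is the semisimple part of $X$. At a generic point of the
axis $x=y=0$, the foliation $\F_0$ contains $X$. We shall see that a Lie
algebroid inducing $\F_0$ must have, at such a point, a derivation lying over
$E$. After a correction, this derivation extends to the origin and gives a
symmetry of $\F_0$. A direct computation then shows that $\F_0$ has no symmetry
of this form.

\subsection{Formal Lie algebroids and their derivations.}

Let $e\geq1$ be an integer and put
\[R=\C[[x,y,z]],\qquad \kappa=\C((z^{1/e})),\qquad S=\kappa[[x,y]].\]
We write $\n$ for the ideal $(x,y)$ of $R$ or of $S$. The letter $\Lambda$
stands for $R$, for $S$, or for one of the six \emph{localized rings}
\[R_x,\quad R_y,\quad R_{xy},\quad S_x,\quad S_y,\quad S_{xy}.\]
All of them are subrings of $S_{xy}$ stable under
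$\partial_x,\partial_y,\partial_z$. They are flat over $R$, because
$\C((z))[[x,y]]$ is the completion of the local ring $R_\n$. Moreover,
$R_x\cap R_y=R$ and $S_x\cap S_y=S$. We denote by $\Theta_\Lambda$ the free
$\Lambda$-module with basis $\partial_x,\partial_y,\partial_z$. A form over
$\Lambda$ is an exterior form in $\dd x,\dd y,\dd z$ with coefficients in
$\Lambda$. We call it \emph{logarithmic} if it is a combination with constant
coefficients of exterior products of $\dd x/x$, $\dd y/y$ and $\dd z/z$. Only
the variables that are invertible in $\Lambda$ can occur in it.

\begin{lemma}\label{deRham}
A closed form over $\Lambda$ is the sum of an exact form and of a logarithmic
form over $\Lambda$. An exact logarithmic form is zero. The elements of
$\Lambda$ with zero differential are the complex numbers.
\end{lemma}

\begin{proof}
Give $x,y,z$ the degrees $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, and give their
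differentials the same degrees. The differential $\dd$ preserves the degree. It
vanishes on the forms of degree zero, which are the logarithmic ones. This gives
the second assertion. If $\omega$ is closed and homogeneous of degree $(i,j,k)$,
Cartan's formula gives
\[i\,\omega=\dd(\iota_{x\partial_x}\omega),\qquad
j\,\omega=\dd(\iota_{y\partial_y}\omega),\qquad
k\,\omega=\dd(\iota_{z\partial_z}\omega).\]
So each component of nonzero degree of a closed form has a primitive. The sum of
these primitives is a form over $\Lambda$, since $\Lambda$ is stable under the
multiplication of each monomial by an arbitrary constant. The last assertion is
the case of functions.
\end{proof}

A \emph{formal Lie algebroid} is a Lie algebroid $A$ over $R$, with anchor
$\rho:A\to\Theta_R$. The Leibniz rule extends its bracket to
$A_\Lambda=A\otimes_R\Lambda$.

\begin{definition}
A derivation of $A_\Lambda$ with symbol $\sigma(D)\in\Theta_\Lambda$ is a
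$\C$-linear map $D:A_\Lambda\to A_\Lambda$ such that
$D(fa)=fDa+\sigma(D)(f)\,a$ and
\begin{equation}\label{derivation}
\rho(Da)=[\sigma(D),\rho(a)],\qquad D[a,b]=[Da,b]+[a,Db].
\end{equation}
\end{definition}

For instance, $\ad a=[a,\cdot\,]$ is a derivation with symbol $\rho(a)$. It is
enough to check (\ref{derivation}) on a basis. Indeed, the difference between
the two sides of the first identity is $\Lambda$-linear in $a$. Once it
vanishes, the difference in the second identity is $\Lambda$-bilinear. In
particular, a derivation extends to any larger ring of our list.

\subsection{Derivations outside the axis.}

In this subsection and in the next one, we assume that
\begin{equation}\label{transitive}
\rho:A_\Lambda\to\Theta_\Lambda\quad\textit{is surjective for }
\Lambda=R_x\textit{ and }\Lambda=R_y.
\end{equation}
It is then surjective over all the localized rings. The arguments of this
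subsection are a formal version of the theory of transitive Lie algebroids of
K. Mackenzie \cite[Chapter 7]{Mackenzie}.

The kernel $K$ of $\rho:A\to\Theta_R$ is a Lie algebra over $R$. Let $Z$ be its
center and let $\Out=\operatorname{Der}_R(K)/\ad K$. These are finitely
generated $R$-modules, and their formation commutes with the flat extensions
$R\subset\Lambda$. An element $a\in A_\Lambda$ acts on $Z_\Lambda$ by $\ad a$,
and on $\Out_\Lambda$ by the commutator with $\ad a$. These actions are
$\Lambda$-linear in $a$ and vanish for $a\in K_\Lambda$. Thus, when $\Lambda$ is
a localized ring, they define flat connections on $Z_\Lambda$ and
$\Out_\Lambda$. These connections are compatible with the inclusions between the
localized rings.

\begin{lemma}\label{trivial}
There are complex vector spaces of finite dimension $\z\subset A$ and
$\mathfrak{o}$ such that, for all the localized rings and compatibly with their
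inclusions,
\[Z_\Lambda=\Lambda\otimes_\C\z,\qquad\Out_\Lambda=\Lambda\otimes_\C\mathfrak{o},\]
the connections being $\dd\otimes1$.
\end{lemma}

\begin{proof}
Let $N$ be $Z$ or $\Out$. The map $N_x\to N^{**}_x$ is horizontal. So its kernel
and its cokernel are finitely generated torsion $R_x$-modules with a connection.
Their annihilators are nonzero ideals stable under the partial derivatives. Such
an ideal contains a nonzero power series, hence a unit. Therefore
$N_x=N_x^{**}$, and in the same way $N_y=N_y^{**}$. From $R=R_x\cap R_y$ we get
$N^{**}=N_x^{**}\cap N_y^{**}$, so the connection preserves $N^{**}$. A finitely
generated $\C[[x,y,z]]$-module with a flat connection has a basis of horizontal
elements \cite[Proposition 8.9]{Katz}. This provides $\z$ and $\mathfrak{o}$.
Finally, $\z\subset A_{R_x}\cap A_{R_y}=A$.
\end{proof}

Let $\Lambda$ be a localized ring and let $D$ be a derivation of $A_\Lambda$. By
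(\ref{transitive}), we can write $D=\ad a+D^0$, where $D^0$ has symbol zero.
Then $D^0$ is $\Lambda$-linear and takes its values in $K_\Lambda$. The class in
$\Out_\Lambda$ of its restriction to $K_\Lambda$ does not depend on $a$. This
class is horizontal, because $[\ad b,D^0]=-\ad(D^0b)$ for all $b\in A_\Lambda$.
So it is an element of $\mathfrak{o}$, which we denote by $[D]$.

Given a $1$-form $\alpha$ over $\Lambda$ with values in $\z$, we set
$D_\alpha(a)=\alpha(\rho(a))$. Then
\begin{equation}\label{Dalpha}
[D_\alpha a,b]+[a,D_\alpha b]-D_\alpha[a,b]=\dd\alpha(\rho(a),\rho(b)).
\end{equation}
Hence $D_\alpha$ is a derivation, with symbol zero, if and only if $\alpha$ is
closed. In this case $[D_\alpha]=0$. For $h\in Z_\Lambda$, we have
$\ad h=-D_{\dd h}$.

\begin{lemma}\label{outer}
Let $\Lambda$ be a localized ring.
\begin{enumerate}
\item[a)] If $[D]=0$, then $D=\ad a+D_\alpha$, where $a\in A_\Lambda$ and
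$\alpha$ is a logarithmic $1$-form over $\Lambda$ with values in $\z$.
\item[b)] If $\ad h=D_\alpha$ with $h\in A_\Lambda$ and $\alpha$ logarithmic,
then $\alpha=0$ and $h\in\z$.
\item[c)] If $\Lambda$ is $R_x$ or $R_y$, any element of $\mathfrak{o}$ is the
class of a derivation of $A_\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) After subtracting some $\ad a$, we may assume that $D$ has symbol zero and
vanishes on $K_\Lambda$. For $b\in A_\Lambda$ and $k\in K_\Lambda$, we get
$[Db,k]=D[b,k]=0$. So $D$ takes its values in $Z_\Lambda$ and factors through
$\rho$. In other words, $D=D_\alpha$, and $\alpha$ is closed by (\ref{Dalpha}).
We conclude with Lemma \ref{deRham} and the relation $D_{\dd h}=-\ad h$.

b) The derivation $\ad h$ has symbol zero and vanishes on $K_\Lambda$. Thus
$h\in Z_\Lambda$ and $\alpha=-\dd h$. By Lemma \ref{deRham}, $\alpha=0$ and
$h\in\z$.

c) Represent the given element by a $\Lambda$-linear derivation $\theta$ of
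$K_\Lambda$. Choose $e_1,e_2,e_3\in A_\Lambda$ with anchors
$\partial_x,\partial_y,\partial_z$. Since the class of $\theta$ is horizontal,
there are $k_i\in K_\Lambda$ such that $[\theta,\ad e_i]=\ad k_i$ on
$K_\Lambda$. Let $P:A_\Lambda\to K_\Lambda$ be the $\Lambda$-linear map that
extends $\theta$ and sends $e_i$ to $k_i$. Put
\[\omega(a,b)=[Pa,b]+[a,Pb]-P[a,b].\]
This form is $\Lambda$-bilinear. By the choice of $P$, it vanishes as soon as
one of its arguments lies in $K_\Lambda$. Moreover, $\omega$ is the
Chevalley--Eilenberg differential of $P$, seen as a cochain of $A_\Lambda$ with
values in $K_\Lambda$. So it is a cocycle. For $k\in K_\Lambda$, the cocycle
relation on $(k,a,b)$ reduces to $[k,\omega(a,b)]=0$. Hence $\omega$ is the
pull-back by $\rho$ of a closed $2$-form with values in $\z$. Only one variable
is invertible in $\Lambda$, so there is no nonzero logarithmic $2$-form over
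$\Lambda$. By Lemma \ref{deRham}, our $2$-form is therefore equal to
$\dd\alpha$ for some $\alpha$. By (\ref{Dalpha}), $P-D_\alpha$ is a derivation,
and it has the required class.
\end{proof}

\subsection{Extension of a derivation to the origin.}

The next statement is where the freeness of $A$ at the origin is essential.

\begin{proposition}\label{extension}
Let $A$ be a formal Lie algebroid satisfying (\ref{transitive}). For any
derivation $D$ of $A_S$, there is a derivation $D'$ of $A$ such that
\[\sigma(D')-\sigma(D)\in\rho(A_S).\]
\end{proposition}

\begin{proof}
The extensions of $D$ to $S_x$ and to $S_y$ have the same class
$[D]\in\mathfrak{o}$, since they agree over $S_{xy}$. By Lemma \ref{outer} c),
there are derivations $D_1$ of $A_{R_x}$ and $D_2$ of $A_{R_y}$ with this class.
By Lemma \ref{outer} a),
\[D_1-D=\ad a_1+D_{\alpha_1},\qquad D_2-D=\ad a_2+D_{\alpha_2},\]
with $a_1\in A_{S_x}$ and $a_2\in A_{S_y}$. The logarithmic form $\alpha_1$
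involves only $\dd x/x$ and $\dd z/z$. Its part in $\dd x/x$ is defined over
$R_x$, so we can remove it by modifying $D_1$. We proceed in the same way with
$D_2$. Thus we may assume that $\alpha_1$ and $\alpha_2$ belong to
$\z\,\dd z/z$.

Over $R_{xy}$, the same lemma gives
\[D_1-D_2=\ad c+D_\alpha,\qquad c\in A_{R_{xy}},\qquad
\alpha\in\z\,\frac{\dd x}{x}+\z\,\frac{\dd y}{y}.\]
Comparing these relations over $S_{xy}$, we find
$\ad(a_1-a_2-c)=D_{\alpha-\alpha_1+\alpha_2}$. By Lemma \ref{outer} b), the form
$\alpha-\alpha_1+\alpha_2$ vanishes, so $\alpha=0$, and $a_1-a_2-c\in\z$. Adding
this element of $\z$ to $c$ does not change $\ad c$. So we may assume that
\[D_1-D_2=\ad c,\qquad c=a_1-a_2\in A_{R_{xy}}.\]

Now fix a basis of $A$ over $R$. The coordinates of $c$ belong to $R_{xy}$. They
also belong to $S_x+S_y$, so they contain no monomial $x^iy^jz^k$ with both
$i<0$ and $j<0$. Separating the monomials with $j\geq0$ from the others, we can
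write
\[c=c_1-c_2,\qquad c_1\in A_{R_x},\quad c_2\in A_{R_y}.\]
Set $D'=D_1-\ad c_1=D_2-\ad c_2$. This derivation and its symbol are defined
over $R_x\cap R_y=R$. Likewise, $a=a_1-c_1=a_2-c_2$ is defined over
$S_x\cap S_y=S$. Since $D'-D=\ad a+D_{\alpha_1}$, we get
$\sigma(D')-\sigma(D)=\rho(a)$.
\end{proof}

\subsection{A derivation lying over the semisimple part.}

For a Lie algebra of finite dimension, it is classical that the generalized
eigenspaces of a derivation form a grading, and that any additive function of
the eigenvalues defines a new derivation. We adapt this argument to $A_S$. Some
care is needed, because the bracket is not $\kappa$-bilinear.

\begin{proposition}\label{euler}
Let $A$ be a formal Lie algebroid. Suppose that, for $e=1$, there exists
$a\in A_S$ such that $\rho(a)=X$. Then, for a suitable $e$, the Lie algebroid
$A_S$ has a derivation with symbol $E$.
\end{proposition}

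\begin{proof}
The vector field $X$ kills $\kappa$ and preserves $\n$. So $T=\ad a$ is
$\kappa$-linear and preserves each $\n^kA_S$. By Puiseux's theorem, we can
choose $e$ so that the eigenvalues $\beta_1,\ldots,\beta_r$ of $T$ on
$A_S/\n A_S$, listed with multiplicities, lie in $\kappa$. For $\beta\in\kappa$,
let
\[A^\beta=\bigcup_{m\geq1}\ker(T-\beta)^m\subset A_S.\]
The operator $X-k$ is nilpotent on the homogeneous polynomials of degree $k$ in
$\kappa[x,y]$. By the Leibniz rule, such a polynomial $f$ satisfies
\begin{equation}\label{shift}
fA^\beta\subset A^{\beta+k}.
\end{equation}

\emph{A graded basis.} The eigenvalues of $T$ on $\n^kA_S/\n^{k+1}A_S$ are the
$\beta_l+k$. As $A_S$ is complete, for a given $\beta$ the operator $T-\beta$ is
bijective on $\n^kA_S$ when $k$ is large. Hence any generalized eigenvector of
$T$ in $A_S/\n A_S$ lifts to a generalized eigenvector in $A_S/\n^kA_S$, and
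then in $A_S$. We obtain a basis $b_1,\ldots,b_r$ of $A_S$ over $S$ with
$b_l\in A^{\beta_l}$. Using (\ref{shift}) and reducing modulo the powers of
$\n$, we see that $A^\beta$ is spanned over $\kappa$ by the $x^iy^jb_l$ such
that $i+j+\beta_l=\beta$.

\emph{The anchor.} We have $\rho\circ T=\ad X\circ\rho$. The module $\Theta_S$
is the product of the eigenspaces of $\ad E$. They have finite dimension over
$\kappa$, the eigenvalues are integers, and $\ad X-\ad E$ is nilpotent on each
of them. Therefore, for $b\in A^\beta$,
\begin{equation}\label{anchor}
\textit{either}\quad\rho(b)=0,\qquad\textit{or}\quad\beta\in\mathbb{Z}
\quad\textit{and}\quad[E,\rho(b)]=\beta\rho(b).
\end{equation}
In particular, for $\gamma\in\kappa$, the element
$\rho(b)(\gamma)=\rho(b)(z)\,\partial_z\gamma$ is either zero or a homogeneous
polynomial of degree $\beta$ in $\kappa[x,y]$.

\emph{The bracket.} Let $b\in A^\beta$ and $c\in A^\gamma$. The Jacobi identity
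and the Leibniz rule give
\begin{align*}
(T-\beta-\gamma)[b,c]={}&[(T-\beta)b,c]+[b,(T-\gamma)c]\\
&+\rho(b)(\gamma)\,c-\rho(c)(\beta)\,b.
\end{align*}
The last two terms lie in $A^{\beta+\gamma}$ by (\ref{shift}). Suppose that
$(T-\beta)^mb=0$ and $(T-\gamma)^{m'}c=0$. An induction on $m+m'$ then shows
that
\begin{equation}\label{grading}
[A^\beta,A^\gamma]\subset A^{\beta+\gamma}.
\end{equation}

\emph{The derivation.} Let $\ell:\kappa\to\C$ be the additive map that sends a
Laurent series to its constant term. Define
\[D\Bigl(\sum f_lb_l\Bigr)=\sum\bigl(E(f_l)+\ell(\beta_l)f_l\bigr)b_l.\]
This operator satisfies the Leibniz rule with symbol $E$, and it acts on
$A^\beta$ as the multiplication by the complex number $\ell(\beta)$. By
(\ref{anchor}) and (\ref{grading}), the identities (\ref{derivation}) hold on
the basis $b_1,\ldots,b_r$. So $D$ is a derivation.
\end{proof}

\subsection{The foliation $\F_0$.}

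Recall that $\F_0$ is generated by $Y=(z-y)X$ and by $\n^3\Theta$. All these
vector fields preserve the ideal $\n^3$, so they normalize $\n^3\Theta$. It
follows that $\F_0$ is closed under the bracket.

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $\F_0$ is induced near the origin by a Lie algebroid in one of the
four categories. Take the Taylor series of its anchor and of its structure
functions in a local frame, and extend the scalars to $\C$. We obtain a formal
Lie algebroid $A$ such that
\[\rho(A)=R\,Y+\n^3\Theta_R.\]
It satisfies (\ref{transitive}). Since $z-y$ is a unit of $S$, we have
$\rho(A_S)=S\,X+\n^3\Theta_S$. By Propositions \ref{euler} and \ref{extension},
$A$ has a derivation whose symbol $\xi\in\Theta_R$ can be written
\[\xi=E+gX+\eta,\qquad g\in S,\quad\eta\in\n^3\Theta_S.\]
As $\n^2X\subset\n^3\Theta_S$, we may assume that $g$ is a polynomial of degree
at most one in $\kappa[x,y]$. The series $\xi(x)$ belongs to $R$ and is
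congruent to $x+gx$ modulo $\n^3$. Hence $g\in R$, and consequently
$\eta\in\n^3\Theta_R$.

By (\ref{derivation}), we have $[\xi,Y]\in\rho(A)$. Moreover,
$[\eta,Y]\in\n^3\Theta_R$ and, since $[E,X]=0$,
\[[E+gX,Y]=-\bigl(y+g\,(x+y)\bigr)X-X(g)\,Y.\]
Therefore $\bigl(y+g\,(x+y)\bigr)X$ belongs to $R\,Y+\n^3\Theta_R$. Looking at
the coefficient of $\partial_x$, we find $f\in R$ such that
\[y+g\,(x+y)-f\,(z-y)\in\n^2.\]
Substituting $z=y$ and keeping the linear part, we obtain
\[y+g(0)\,(x+y)=0.\]
The coefficient of $x$ gives $g(0)=0$, whereas the coefficient of $y$ gives
$g(0)=-1$. This contradiction proves the theorem.
\end{proof}

\begin{remark}
For $n>3$, the generators of $\F_0$ define a foliation of $\K^3\times\K^{n-3}$
which is tangent to $\K^3\times\{0\}$. A Lie algebroid inducing it near the
origin would restrict to this submanifold and would induce $\F_0$. On the other
hand, in dimension one an analytic foliation is locally free. Together with
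Theorem \ref{T1}, this proves the equivalence stated in the introduction.
\end{remark}

\begin{remark}
By Theorem \ref{T2}, the foliation $\F_0+\m^k\Theta$ is induced by a Lie
algebroid for every $k$. So a foliation that no Lie algebroid induces can agree,
up to an arbitrarily high order, with foliations that are induced by Lie
algebroids.
\end{remark}

\end{document}
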